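# Future stability of small black holes in a perfect fluid with linear equation of state $p=K\rho$ for the Einstein–Euler system with positive cosmological constant: The range $0<K<\frac13$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, without symmetry assumptions, that slowly rotating Kerr–de Sitter black holes of small mass are nonlinearly stable when immersed in an expanding, self-gravitating perfect fluid with $p=K\rho$, $0<K<\frac13$. We construct an exponentially decaying transonic flow on Schwarzschild–de Sitter which joins Michel accretion to the Hubble flow. Low density data near this flow, with no vorticity near the sphere separating inflow from outflow, launch global shock-free solutions in a region containing both horizons. The metric converges exponentially to a Kerr–de Sitter metric. The fluid converges to a self-similar flow which is determined, up to its amplitude, by the final mass and angular momentum. Some restriction on vorticity and sound speed is necessary: an arbitrarily weak vortex line joining the horizons prevents convergence, and beyond radiation the background has a growing tilt mode.

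## 1. Introduction

A universe filled with a perfect fluid and driven by a cosmological constant $\Lambda>0$ obeys

$$\mathrm{Ric}-\tfrac12Rg+\Lambda g=T,\qquad \operatorname{div}T=0,\qquad T=(\rho+p)u\otimes u+pg. \tag{1.1}$$

We take $p=K\rho$, where $K\in(0,1)$ is the squared sound speed, and normalize $\Lambda=3$. In terms of the one-form $v=\rho^{K/(1+K)}u^\flat$, the Euler equations are

$$\iota_u\,dv=0,\qquad \operatorname{div}\big(\rho^{1/(1+K)}u\big)=0. \tag{1.2}$$

In particular, the vorticity $dv$ is transported by the flow. Initial data $(\mathring g,\mathring k,\mathring\rho,\mathring u)$ consist of the two fundamental forms, the density and the tangential velocity, subject to the constraint equations.

### 1.1 Cosmological fluids without black holes

For $0<K<\frac13$, the FLRW solutions are future stable. This was shown by Rodnianski–Speck [RS] for irrotational flows and by Speck [Sp] in general. Beyond radiation, the fluid velocity tends to become null. Fournodavlos–Marshall–Oliynyk proved the stability of homogeneous solutions with such extreme tilt for $\frac13<K<\frac37$ [FMO1], and for two fluids up to $K<\frac57$ [FMO2]. Rendall [Re] predicted that the density contrast blows up where the tilt vanishes; see [Ol, Ma].

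All of these solutions are nearly homogeneous. In a universe that contains a black hole, part of the fluid is accreted, the rest escapes with the expansion, and both streams become supersonic. We ask whether such a configuration settles down, and to what.

### 1.2 Black holes without cosmological fluids

Hintz–Vasy [HV] proved the nonlinear stability of slowly rotating Kerr–de Sitter spacetimes in vacuum. See [Fa] for a second proof, [Hi1] for electrovacuum, [HPV] for a conditional result in the full subextremal range, and [FS] for the expanding region.

A fluid of small density cannot simply be added to these theorems as an error term. The equations (1.2) are invariant under $\rho\mapsto\delta\rho$, so a dilute fluid forms shocks as readily as a dense one. Nor do the steady radial flows of [Mi, MMK] provide a background: their radial velocity has one sign, so they cannot cross both future horizons. We know of no earlier nonlinear stability theorem without symmetry for a black hole coupled to a perfect fluid.

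### 1.3 Main results

#### 1.3.1 The transonic backgrounds

Let $f=1-2m/r-r^2$. Given a function $U(r)$ with $f+U^2>0$, set $W=\sqrt{f+U^2}$ and write the Schwarzschild–de Sitter metric as

$$\tilde g=-W^2d\tau^2+W^{-2}(dr-UW\,d\tau)^2+r^2g_{\mathbb S^2}.$$

The irrotational flow

$$\tilde u=W^{-1}\partial_\tau+U\partial_r,\qquad \tilde\rho=e^{-\nu\tau}W^{-(1+K)/K},\qquad \nu=(1+K)\lambda, \tag{1.3}$$

solves (1.2) on $\tilde g$ exactly when

$$\partial_r\big(r^2UW^{-1/K}\big)=\lambda r^2W^{-1-1/K}. \tag{1.4}$$

For $m=0$, the Hubble flow is $U=r$, $\lambda=3$. For small $m>0$, Proposition 2.1 provides $\lambda=3+o(1)$ and a solution that passes smoothly through two sonic points and both horizons. By (1.4), $U$ vanishes on exactly one sphere, which we call the *turnaround sphere*.

#### 1.3.2 Framework

As in [HV], we work on $\mathcal M=[0,\infty)_t\times\Sigma$. Here $\Sigma$ is a spherical shell extending slightly beyond the event and cosmological horizons, the slices $\Sigma_t$ are spacelike, and $t-\tau$ is a smooth function of $r$. The lateral boundaries are spacelike and require no boundary conditions. The Kerr–de Sitter metrics form a smooth family $g_b$ of $t$-independent metrics on $\mathcal M$. The parameter $b\in\mathbb R^4$ records mass and angular momentum, and $\tilde g=g_{\tilde b}$ for $\tilde b=(m,0)$.

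#### 1.3.3 Main theorem

**Theorem 1.1.** *Let $0<K<\frac13$ and let $m>0$ be sufficiently small, depending on $K$. There is $\alpha_0>0$ with the following property. For every $q\ge2$ and every neighborhood $\mathcal O\subset\Sigma$ of the turnaround sphere, there are $N$ and $\varepsilon>0$ for which the statement below holds.*

*Suppose that the data satisfy the constraints, that their vorticity vanishes in $\mathcal O$, and that for some $\delta>0$*

$$\|\mathring g-\tilde g|_{\Sigma_0}\|_{H^{N+1}}+\|\mathring k-\tilde k\|_{H^N}+\|\mathring u-\tilde u|_{\Sigma_0}\|_{H^N}+\Big\|\log\frac{\mathring\rho}{\delta\tilde\rho}\Big\|_{H^N}+\delta\le\varepsilon .$$

*Then (1.1) has a classical solution on all of $\mathcal M$ with these data and with $\rho>0$. There are $b$ near $\tilde b$ and $c>0$ such that*

$$\|g-g_b\|_{C^q(\Sigma_t)}+\|u-u_b\|_{C^q(\Sigma_t)}+\Big\|\log\frac{\rho}{c\,e^{-\nu_bt}\rho_b}\Big\|_{C^q(\Sigma_t)}\le Ce^{-\alpha_0t}. \tag{1.5}$$

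*Here $(e^{-\nu_bt}\rho_b,u_b)$ is an irrotational solution of (1.2) on $g_b$, with $\rho_b,u_b$ independent of $t$ and $\nu_b$ near $\nu$. This solution depends on the data only through $b$.*

*Proof.* Global existence is proved in Section 4, and the asymptotics in Section 5.1. ∎

The next theorem explains the two hypotheses on the fluid. A *vortex line* is a curve in $\Sigma_0$ along which $dv|_{\Sigma_0}$ is nonzero and annihilates the tangent vector.

**Theorem 1.2.**

*(a) Let $0<K<1$. Let $(\rho,u)$ be a $C^2$ solution of (1.2) on $(\mathcal M,g)$ with $\rho>0$, $dt(u)>0$, and $u$ pointing outwards on the lateral boundaries. If a vortex line joins the two boundary spheres of $\Sigma_0$ transversally, then*

$$\inf_{t,r}\int_{\mathbb S^2_{t,r}}|dv|>0 .$$

*Hence, if $g$ is bounded in $C^1$ and $\rho\to0$ uniformly, then $|u|+|\partial u|+|\partial\log\rho|$ is unbounded. In particular, (1.5) fails.*

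*(b) Let $\frac13<K<1$, $K\neq\frac23$, and let $m$ be small. The linearization of (1.2) at (1.3) has a smooth irrotational dipole mode. Relative to the background, it grows at the exponential rate $3K-1+o(1)$ as $m\to0$.*

**Remark 1.3.** The fluid data may be prescribed freely. Since no boundary conditions are imposed, the linearized constraint map on $\Sigma$ is surjective: it is underdetermined elliptic, and Killing initial data vanishing on an open set vanish identically. The implicit function theorem then solves the constraints for small $\delta$. Adding an arbitrarily small multiple of $\sin^2\theta\,d\varphi$ to a closed $\mathring v$ produces data as in Theorem 1.2(a).

**Remark 1.4.** We do not treat large masses, rapid rotation, the endpoint $K=\frac13$, or the expanding region beyond $\mathcal M$. Theorem 1.2(b) is a linear statement.

### 1.4 Method of proof

Relative to the decaying background, sound waves are amplified like $e^{\nu t/2}$. Decay therefore requires a spectral gap larger than $\nu/2$, which positivity of the energy does not give. For $m=0$, the acoustic decay rates are $\frac32(1\pm K)+l+2n$, where $l$ is the angular degree. The dipole rate exceeds $\nu/2$ precisely when $K<\frac13$.

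We show that the gap survives for small $m$, uniformly in the frequency and in $l$. The main device is a chain of three Darboux transformations which moves the frequency into the upper half-plane. For the wave and Klein–Gordon equations on Kerr–de Sitter, small mass limits were studied by other methods in [HX, Hi2].

The final flow is not explicit, so decay must hold for all nearby stationary operators. We obtain this from a finite-time inequality, in the manner of Hennion [He] and Keller–Liverani [KL]. Its proof adapts Dyatlov's argument for normally hyperbolic trapping [Dy], which builds on [WZ]. It uses the acoustic analogue of the commutator field of [HK, Mv].

The nonlinear argument runs over geometrically growing time intervals. On each interval we freeze the fluid coefficients and update the gauge, the black hole parameters and the constant in the fluid potential. Lost derivatives are recovered by interpolation with a growing top order energy, as in Fang's vacuum proof [Fa]. The limiting flow on Kerr–de Sitter is produced by this iteration. From the vacuum theory we use only the linear result of [HV].

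### 1.5 Outline of the paper

Section 2 contains the reduced equations and the linear statements. Section 3 sets up the induction, and Section 4 closes it. Section 5 determines the final state and proves Theorem 1.2(a). Appendices A, B and C treat the background, its modes, and linear decay.

### 1.6 Notation

We view $\Sigma$ as a shell in $\mathbb R^3$ and measure tensors by their Cartesian components. *Stationary* means independent of $t$, and $\partial$ is the spacetime gradient. We write $F[t]=(F,\partial_tF)|_{\Sigma_t}$, and $\|\cdot\|_j$ is the norm of $H^{j+1}\times H^j$. Auxiliary symbols introduced in a proof are local to it.

## 2. Formulation of the stability problem

### 2.1 The reduced equations

Suppose $dv=0$, and write $v=d(e^{-\psi})$. Put

$$X=-g^{-1}(d\psi,d\psi),\qquad s=\frac{1-K}{2K},\qquad \varrho=e^{-(1+K)\psi/K}.$$

Then $u=-X^{-1/2}\nabla\psi$ and $\rho=\varrho X^{s+1}$, and (1.2) becomes the quasilinear wave equation

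$$\mathcal N(g,\psi):=\operatorname{div}(X^s\nabla\psi)+K^{-1}X^{s+1}=0. \tag{2.1}$$

The background is $\tilde\psi=\tilde\mu\tau+\text{const}$, with $\tilde\mu=K\lambda$. The *change of potential*

$$\psi\mapsto\psi-\log(1+ce^{\psi}) \tag{2.2}$$

adds $c$ to $e^{-\psi}$. It leaves $\rho$, $u$ and $e^{-\psi/K}\mathcal N$ unchanged. Thus the linearization $P_{g,\psi}$ of $\mathcal N$ in $\psi$ satisfies

$$P_{g,\psi}1=0,\qquad P_{g,\psi}e^{\psi}=K^{-1}\mathcal N(g,\psi)\,e^\psi. \tag{2.3}$$

Let $\Upsilon(g)_\mu=g_{\mu\kappa}g^{\alpha\beta}(\Gamma(g)-\Gamma(\tilde g))^\kappa_{\alpha\beta}$. Let $\tilde\delta^*$ be the stationary zeroth order modification of the symmetric gradient of $\tilde g$ constructed in [HV]. For a prescribed one-form $\mathcal H$, we couple (2.1) to

$$\mathrm{Ric}(g)-\Lambda g-\tilde\delta^*(\Upsilon(g)-\mathcal H)=T-\tfrac12(\operatorname{tr}T)g. \tag{2.4}$$

The right side is $\varrho$ times a smooth function of $(g,\partial\psi)$. By the Bianchi identity and (2.1), $\Upsilon(g)-\mathcal H$ solves a homogeneous wave equation. If it vanishes initially and the constraints hold, it vanishes everywhere, and we obtain a solution of (1.1).

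### 2.2 The background and its acoustic geometry

The inverse acoustic metric is $h^{-1}=\tilde g^{-1}-2s\,\tilde u\otimes\tilde u$. Set $D=h^{rr}=W^2-U^2/K$. Up to a constant factor, $\tilde P=P_{\tilde g,\tilde\psi}$ is given by

$$\tilde Pw=e^{\nu\tau}\operatorname{div}\big(e^{-\nu\tau}W^{-2s}h^{-1}dw\big). \tag{2.5}$$

Let $\mathcal S$ denote the class of functions of $r$ all of whose $r\partial_r$-derivatives, including the zeroth, are bounded on the subsonic interval $\{D\ge0\}$. The bounds are uniform in $m$ and in any further parameters except $K$.

**Proposition 2.1.** *Let $K\in(0,1)\setminus\{\frac13,\frac23\}$. For small $m$ there are $\lambda=3+o(1)$ and an analytic solution $U$ of (1.4) on $[m,2]$ with the following properties.*

1. *$D$ has exactly two zeros $r_1\asymp m$ and $r_2\to\sqrt K$. Both are simple, and $U(r_1)<0<U(r_2)$. Away from $r=0$, $U\to r$ as analytic functions when $m\to0$.*
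2. *$U,W^{\pm1}\in\mathcal S$, and $D\asymp(1-r_1/r)(1-r/r_2)$ on $[r_1,r_2]$.*
3. *On $[r_1,r_2]$, $D/r^2$ has a single critical point $r_0\asymp m$, a nondegenerate maximum. Define*
$$B=\frac{D/r^2}{D(r_0)/r_0^2},\qquad a=\operatorname{sgn}(r-r_0)\sqrt{1-B},\qquad \kappa=\frac{\sqrt K\,(2D-r\partial_rD)}{2ra}.$$
*Then $a$, $(1-r_0/r)/a$ and $r\kappa$ belong to $\mathcal S$, and $\kappa\ge\max(c/r,\frac9{10})$ with $c>0$ independent of $m$.*

The proof is in Appendix A. On $(r_1,r_2)$, introduce coordinates by

$$dx=\frac{dr}{\sqrt KD},\quad x(r_0)=0,\qquad dt_a=d\tau+\frac{U}{\sqrt KW}\,dx .$$

Then, with $'=\partial_x$,

$$h^{-1}=\frac{-\partial_{t_a}^2+\partial_x^2}{KD}+r^{-2}g_{\mathbb S^2}^{-1},\qquad a'=\kappa B,\qquad B'=-2\kappa aB. \tag{2.6}$$

Write $\kappa_i=\kappa(r_i)$ and $\gamma=\kappa(r_0)$. Thus $\kappa_1\asymp\gamma\asymp m^{-1}$ and $\kappa_2\to1$. Near $r_i$, the function $e^{-2\kappa_i|x|}$ is an analytic coordinate, and $t_a-\tau-|x|$ is analytic in $r$.

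### 2.3 The linear estimates

Fix $K<\frac13$ and a small $m$. Write $g_b'(\dot b)$ for the derivative of $g_b$ in the direction $\dot b$.

**Theorem 2.2** (Hintz–Vasy [HV, §§4, 5.1, 10]). *There exist constants $\alpha,C,d_0,T_*>0$, a smooth function $\chi(t)$ vanishing near $0$ and equal to $1$ for $t\ge T_*$, and a finite-dimensional space $\Theta$ of smooth one-forms supported in $\{0<t<T_*\}$, with the following property. For every $b$ near $\tilde b$ and all Cauchy data $\dot g[0]$, there are $\dot b\in\mathbb R^4$ and $\theta\in\Theta$ such that the solution of*

$$D_{g_b}(\mathrm{Ric}-\Lambda)\dot g-\tilde\delta^*\big(D_{g_b}\Upsilon(\dot g-\chi g_b'(\dot b))-\theta\big)=0 \tag{2.7}$$

*satisfies, for $t\ge0$,*

$$|\dot b|+|\theta|+e^{\alpha t}\|(\dot g-g_b'(\dot b))[t]\|_0\le C\|\dot g[0]\|_{d_0}.$$

The data need not satisfy the linearized constraints. Indeed, by the choice of $\tilde\delta^*$, every nondecaying generalized mode of the gauged operator at $\tilde b$ satisfies the gauge condition. It is therefore a linearized Kerr–de Sitter metric plus a Lie derivative, and is absorbed by $(\dot b,\theta)$. The perturbation theory of [HV, §5.1] extends this to nearby $b$ with uniform constants.

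The corresponding result for the fluid is proved in Appendix C. We may use the same $\alpha$ and $d_0$ in both.

**Proposition 2.3.** *Let $P$ be a real stationary second order operator with $P1=0$, whose coefficients are sufficiently close to those of $\tilde P$ in $C^{d_0}$.*

*(i) Suppose that $Pe^\psi=0$ for some $\psi$ such that $d\psi$ is stationary and sufficiently $C^{d_0}$-close to $d\tilde\psi$. Then every solution of $Pw=0$ satisfies*

$$\inf_{c_0,c_1}\|(w-c_0-c_1e^\psi)[t]\|_0\le Ce^{-\alpha t}\|w[0]\|_{d_0},$$

*with $C$ independent of $P$ and $\psi$.*

*(ii) If $w\in C^{d_0}$, $Pw=0$ and $dw$ is stationary, then $w$ is constant.*

## 3. Norms, time scales, and inductive assumptions

The parameters are chosen in the following order:

- $\alpha_*=\min(\alpha/4,\nu/10)$ and $d=\max(d_0,q)+10$;
- $\eta\in(0,\frac12)$ small;
- $N$ large;
- $t_0$ large;
- $\varepsilon$ small.

Constants denoted by $C$ do not depend on $\eta,N,t_0$ or on the index $n$ below. After a time translation, the initial slice is $\Sigma_{t_0}$. Set

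$$t_n=(1+\eta)^nt_0,\qquad \varepsilon_n=e^{-\alpha_*t_n},\qquad \mathcal V=\big(g-\tilde g,\ \partial(g-\tilde g),\ \partial(\psi-\tilde\psi)\big).$$

Note that $\sum_n\varepsilon_n^{1/2}\to0$ as $t_0\to\infty$.

Our inductive assumption is that the solution exists up to $t_n$, that $\mathcal H=\Upsilon(g_{b_n})$ near $t_n$ for some $b_n$, and that

$$\|(g-g_{b_n})[t_n]\|_d\le\varepsilon_n^2,\qquad \|\partial\partial_t\psi(t_n)\|_{H^d}\le\varepsilon_n,\qquad \sup\varrho(t_n)\le\varepsilon_n^4, \tag{3.1}$$

$$|b_n-\tilde b|+\|\partial(\psi-\tilde\psi)(t_n)\|_{H^d}\le\varepsilon_0+\sum_{j<n}\varepsilon_j^{1/2}, \tag{3.2}$$

$$1+\|\mathcal V(t_n)\|_{H^N}\le e^{2C_1t_n}. \tag{3.3}$$

Here $C_1$ is the constant of Proposition 4.1. It is essential that it does not depend on $N$.

## 4. Nonlinear stability estimates

### 4.1 The top order energy

**Proposition 4.1.** *There is $C_1\ge1$ such that for every $N\geq d$ there are $\delta_N,C_N>0$ with the following property. If a solution of (2.1), (2.4) satisfies $\|\mathcal V\|_{C^1(\Sigma_t)}+\sup\varrho+\|\mathcal H\|_{C^{N+1}}\le\delta_N$ on $[t',t'']$, then*

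$$1+\|\mathcal V(t'')\|_{H^N}\le C_Ne^{C_1(t''-t')}\big(1+\|\mathcal V(t')\|_{H^N}\big).$$

*Proof.* We use red-shift commutation, as in [DR]. Each component $\varphi$ of $(g-\tilde g,\psi-\tilde\psi)$ satisfies

$$(\mathcal P+Q^{\alpha\beta}\partial_\alpha\partial_\beta)\varphi=\ell\cdot\mathcal V+F,\qquad \mathcal P=a_1(r)\partial_t^2+a_2(r)\partial_t\partial_r+\Delta(r)\partial_r^2+\Delta_{\mathbb S^2}.$$

Here $\Delta=r^2f$ for the metric and $\Delta=r^2D$ for the fluid. The coefficient $\ell$ is smooth and stationary. The functions $Q$ and $F$ are smooth in their arguments, with

$$Q=O(|\mathcal V|),\qquad F=O(|\mathcal V|^2+\varrho+|\mathcal H|+|\partial\mathcal H|).$$

In the metric equations, $\ell\cdot\mathcal V$ does not involve $\psi$.

In both cases $\Delta$ has two simple zeros. Near them, $A\partial_t-\operatorname{sgn}(\partial_r\Delta)\partial_r$ is future timelike for $\mathcal P$ when $A$ is large. Extend it to a stationary future timelike field $\mathbf n$. Let $\chi_0\ge0$ be supported where $\mathbf n$ has this form, and equal to $1$ near the zeros. Define $Z=\zeta\partial_r$ by

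$$2\partial_r\log\zeta=(1-\chi_0)\,\partial_r\Delta/\Delta .$$

Modulo first order operators and second order terms containing a factor $\partial_t$,

$$[\mathcal P,Z]=(2\Delta\partial_r\zeta-\zeta\partial_r\Delta)\partial_r^2=\chi_0|\partial_r\Delta|\,\mathbf nZ .$$

Let $\mathcal D$ be a product of $N-j$ fields chosen among $\partial_t$ and the rotations. These commute with $\mathcal P$ and $Z$. Let $E_j$ be the sum of the $\mathbf n$-energies of all the functions $Z^j\mathcal D\varphi$, and put $E_{-1}=0$. Then

$$(\mathcal P+Q\partial^2)Z^j\mathcal D\varphi=j\chi_0|\partial_r\Delta|\,\mathbf n(Z^j\mathcal D\varphi)+\ell\cdot Z^j\mathcal D\mathcal V+\mathfrak R .$$

Express time derivatives through the equations and apply the Moser inequalities. This gives

$$\|\mathfrak R\|_{L^2}\le C_N\big(E_{j-1}^{1/2}+\delta_N\|\mathcal V\|_{H^N}+\|\mathcal V\|_{H^{N-1}}+1\big).$$

In the energy identity with multiplier $\mathbf n$, the term proportional to $j$ is a damping term, and the lateral fluxes have the favorable sign. The coefficients $\ell$ and the deformation tensor of $\mathbf n$ do not depend on $N$.

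Form $\mathcal E=\sum_j\epsilon^j(E_j^{\rm metric}+\epsilon'E_j^{\rm fluid})$, with $\epsilon,\epsilon'$ small depending on $N$. The weight $\epsilon$ absorbs the terms $E_{j-1}$. The weight $\epsilon'$ absorbs the metric terms in the fluid equation, for which a different $Z$ was used. Interpolating the $H^{N-1}$ norm and taking $\delta_N$ small, we obtain $\partial_t\mathcal E\le C\mathcal E+C_N$ with $C$ independent of $N$. Finally, $1+\mathcal E$ is comparable to $1+\|\mathcal V\|_{H^N}^2$. ∎

### 4.2 The inductive step

**Proposition 4.2.** *If the inductive assumption holds at $t_n$, then, after a change of potential, it holds at $t_{n+1}$.*

*Proof.* **Step 1. The gauge.** Apply Theorem 2.2 with $b=b_n$ to the data $(g-g_{b_n})[t_n]$, obtaining $\dot g,\dot b,\theta$. Set $b_{n+1}=b_n+\dot b$, and on $[t_n,t_{n+1}]$ put

$$\mathcal H=\Upsilon\big(g_{b_n}+\chi(t-t_n)(g_{b_{n+1}}-g_{b_n})\big)+\theta(t-t_n).$$

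This continues $\mathcal H$ smoothly, and $|\dot b|+|\theta|\le C\varepsilon_n^2$. Since $\eta t_0>T_*$, we have $\mathcal H=\Upsilon(g_{b_{n+1}})$ near $t_{n+1}$.

**Step 2. Rough bounds.** Let $\mu_n$ be the mean of $\partial_t\psi(t_n)$, and freeze the potential:

$$\psi_n=\psi(t_n,\cdot)+\mu_n(t-t_n),\qquad \mathcal N_n=\mathcal N(g_{b_n},\psi_n).$$

The function $\mathcal N_n$ is stationary. Compare it with $\mathcal N(g,\psi)=0$ at $t_n$. By (3.1), (3.2) and the Poincaré inequality,

$$\|(\psi-\psi_n)[t_n]\|_d+\|\mathcal N_n\|_{H^{d-1}}\le C\varepsilon_n .$$

As long as $g-g_{b_n}$ and $\psi-\psi_n$ stay small, we have $\partial_t\psi\ge\tilde\mu/2$, and therefore

$$\varrho(t)\le\varepsilon_n^4e^{-\nu(t-t_n)/2}. \tag{4.1}$$

The ordinary energy estimate, applied first to $g-g_{b_n}$ and then to $\psi-\psi_n$, loses a factor $Ce^{C(t-t_n)}$. Choose $\eta$ so small that this factor is at most $\varepsilon_n^{-1/10}$ for large $t_0$, and so that $\alpha\eta\le\alpha_*/2$. A continuity argument extends the solution to $t_{n+1}$, with

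$$\|(g-g_{b_n})[t]\|_{d-1}\le\varepsilon_n^{1.9},\qquad \|(\psi-\psi_n)[t]\|_{d-1}\le\varepsilon_n^{0.9}. \tag{4.2}$$

**Step 3. The gain for the metric.** By (4.1) and (4.2), $g-g_{b_n}$ solves (2.7) up to an error $O(\varepsilon_n^{3.8})$ in $L^2$. Hence it differs from $\dot g$ by at most $\varepsilon_n^3$ in $\|\cdot\|_0$. Since $\varepsilon_n^{1/2}\le e^{-\alpha\eta t_n}$, Theorem 2.2 gives

$$\|(g-g_{b_{n+1}})[t_{n+1}]\|_0\le Ce^{-\alpha\eta t_n}\varepsilon_n^2. \tag{4.3}$$

**Step 4. The gain for the fluid.** By (2.3), the stationary operator

$$P_n=P_{g_{b_n},\psi_n}-(K\mu_n)^{-1}\mathcal N_n\,\partial_t$$

annihilates both $1$ and $e^{\psi_n}$. By (3.2), Proposition 2.3(i) applies to it.

Expand (2.1) about $(g_{b_n},\psi_n)$ and differentiate in $t$. The stationary term $\mathcal N_n$ disappears, so $w=\partial_t\psi-\mu_n$ satisfies $\|P_nw\|_{L^2}\le C\varepsilon_n^{1.8}$. Also $\|w[t_n]\|_{d_0}\le C\varepsilon_n$. Comparing $w$ with the homogeneous solution having the same data, we find $c_0,c_1$ such that

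$$\|(w-c_0-c_1e^{\psi_n})[t_{n+1}]\|_0\le Ce^{-\alpha\eta t_n}\varepsilon_n .$$

The time derivative in this estimate, together with (4.2), shows that $|c_1|e^{\psi_n}\le C\varepsilon_n^{0.9}$ on $\Sigma_{t_{n+1}}$.

Now perform (2.2) at $t_{n+1}$ with $c=c_1/\mu_n$. This replaces $\partial_t\psi$ by

$$\frac{\partial_t\psi}{1+ce^\psi}=\mu_n+w-c_1e^{\psi_n}+O(\varepsilon_n^{1.8}),$$

where the error is measured in $\|\cdot\|_0$. The new potential therefore satisfies

$$\|\partial\partial_t\psi(t_{n+1})\|_{L^2}\le Ce^{-\alpha\eta t_n}\varepsilon_n,\qquad \|\partial\psi(t_{n+1})-\partial\psi(t_n)\|_{L^2}\le C\varepsilon_n^{0.9}. \tag{4.4}$$

**Step 5. Recovery of derivatives.** For large $t_0$, (3.2), (4.1) and (4.2) imply the hypotheses of Proposition 4.1. The change of potential multiplies $1+\|\mathcal V\|_{H^N}$ by at most a constant depending on $N$. These constants are absorbed by $e^{C_1\eta t_n}$, which proves (3.3) at $t_{n+1}$.

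Interpolate (4.3) and (4.4) with (3.3), and put $\vartheta=d/(N-1)$. The first two quantities in (3.1) at $t_{n+1}$ are bounded by

$$C_N\big(e^{-\alpha\eta t_n}\varepsilon_n^j\big)^{1-\vartheta}e^{3C_1\vartheta t_n},\qquad j=2,1 .$$

We have $\varepsilon_{n+1}^j=e^{-j\alpha_*\eta t_n}\varepsilon_n^j$ and $2\alpha_*<\alpha$. So this bound is at most $\varepsilon_{n+1}^j$ once $N$, and then $t_0$, are large. The same interpolation bounds the increment of the left side of (3.2) by $\varepsilon_n^{1/2}$. The bound on $\varrho$ follows from (4.1), because $\nu/2>4\alpha_*$ and (2.2) changes $\varrho$ by a factor of at most $2$. ∎

### 4.3 Global existence on $\mathcal M$

We first remove the vorticity. In the gauge $\Upsilon(g)=0$ and the variables $(g,u,\log(\rho/\delta))$, the system (1.1) is a symmetrizable hyperbolic system depending smoothly on $\delta\ge0$. The background solves it for $\delta=0$. Background fluid lines that start outside $\mathcal O$ leave $\mathcal M$ within a fixed time. By Cauchy stability, the same holds for the perturbed solution when $\varepsilon$ is small, and this solution stays close to the background until then. At that time $dv=0$ on the whole slice, which we take as the new initial slice.

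Since $\Sigma$ is simply connected, $v=d(e^{-\psi})$ for some $\psi$ with $\partial(\psi-\tilde\psi)=O(\varepsilon)$ in $H^N$ and $\varrho=O(\delta)$. Translate the slice to $t=t_0$ and set $b_0=\tilde b$. For small $\varepsilon$, (3.1)–(3.3) hold with $n=0$. Proposition 4.2 now gives a global solution.

## 5. The final state

### 5.1 Convergence and uniqueness

The increments of $b_n$ and $\partial\psi(t_n)$ are bounded by $\varepsilon_n^{1/2}$, as are the jumps of $\psi$ caused by (2.2). By (4.2) and (3.1), there are $b$ and $\mu$ such that $g\to g_b$ and $\partial_t\psi\to\mu$, and then $\psi-\mu t$ converges as well. The convergence holds in $H^{d}$, and in $H^{d-1}$ for first derivatives, at the rate $e^{-\alpha_*t/3}$. The limit $\psi_\infty$ has stationary differential and solves $\mathcal N(g_b,\psi_\infty)=0$. This proves (1.5), with $\alpha_0=\alpha_*/3$ and $\nu_b=(1+K)\mu/K$.

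Suppose that two such limits $\psi^0,\psi^1$ belong to the same $b$. Their difference is annihilated by

$$P=\int_0^1P_{g_b,\,\psi^0+\theta(\psi^1-\psi^0)}\,d\theta .$$

By Proposition 2.3(ii), it is constant. A constant only changes the amplitude $c$, so Theorem 1.1 is proved. ∎

### 5.2 The obstruction from vorticity

We prove Theorem 1.2(a). Following fluid lines backwards defines a retraction $\pi:\mathcal M\to\Sigma_0$. By (1.2), $dv=\pi^*\Omega$, where $\Omega=dv|_{\Sigma_0}$.

The given vortex line lies in a tube of vortex lines, each of which joins the two boundary spheres. On this tube, $\Omega$ is the pullback of an area form $\Omega_*$ on a cross-section. The map $\pi|_{\mathbb S^2_{t,r}}$ is homotopic to the inclusion of a coordinate sphere, so its image meets every line of the tube. The area formula gives

$$\int_{\mathbb S^2_{t,r}}|dv|\ge\int|\Omega_*|>0 .$$

The last assertion follows from $dv=\rho^{K/(1+K)}\big(du^\flat+\frac K{1+K}\,d\log\rho\wedge u^\flat\big)$. ∎

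## Appendix A. ODE analysis for the transonic backgrounds

We prove Proposition 2.1. Solutions of (1.4) are invariant curves of the planar vector field

$$KD\,\partial_r+\big(K\lambda W-2KUW^2/r+\tfrac12U\partial_rf\big)\partial_U. \tag{A.1}$$

Throughout, $\lambda$ is near $3$.

**Step 1. The region $r\asymp m$.** Put $r=m\hat r$. After rescaling, (A.1) is analytic in $(m,\lambda)$ up to $m=0$. At $m=0$ we have $f=1-2/\hat r$. With $y=U^2/W^2$, the quantity

$$\hat r^4y\big((1-y)/f\big)^{(1-K)/K}$$

is then conserved. It has a nondegenerate saddle at $\hat r=(1+3K)/(2K)$, $y=K$.

Michel's flow is the separatrix with $U<0$ on which $y$ decreases. Outside the saddle it is subsonic, with $U\sim-c\hat r^{-2}$ at infinity. Inside it is supersonic. It continues through $\hat r\le2$, because there $|U|W^{-1/K}$ is a monotone function of $|U|$ with range $(0,\infty)$. The saddle and its separatrix persist for small $m$, on compact intervals of $\hat r$.

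We claim that $\log D$ is strictly concave in $\log\hat r$ on the subsonic part of Michel's flow. Let a dot denote $d/d\log\hat r$. Put

$$e=\dot f/f=2/(\hat r-2),\qquad E=4K-(1-K)e .$$

Then $E$ vanishes at the saddle, and $\dot E=(1-K)e(1+e)$ is positive and decreasing. The conservation law gives

$$\dot y=-\frac{y(1-y)E}{K-y},\qquad \frac{\dot D}D=e+(1-K)\frac{yE}{(K-y)^2}.$$

Integrating the first identity from the saddle, we get

$$\frac{(K-y)^2}{2K(1-y)}\le\int_y^K\frac{K-y_1}{y_1(1-y_1)}\,dy_1=\int E\,d\log\hat r\le\frac{E^2}{2\dot E}.$$

Consequently,

$$\frac{d}{d\log\hat r}\log\frac{yE}{(K-y)^2}=\frac{\dot E}E-\frac{(1-y)(K+y)E}{(K-y)^2}<0 .$$

Thus $\dot D/D$ decreases from $+\infty$ to $0$ with negative derivative. In particular, $D/\hat r^2$ has exactly one critical point, a nondegenerate maximum.

**Step 2. The region $Lm\le r\le1/L$, with $L$ large.** While $|U|\le\sqrt K/4$, we have $W\asymp1$, and integrating (1.4) gives

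$$|U|\le C(m^2/r^2+r),$$

with $C$ independent of $L$. So the solution crosses the whole region.

The equation has the form $r\partial_rU=\mathcal F(U,m/r,r,\lambda)$, where $\mathcal F$ is analytic and vanishes at $(0,0,0,\lambda)$. Hence $(r\partial_r)^jU=O(m/r+r)$ for every $j$.

For $m=0$ the equation reads $r\partial_rU=-2U+\lambda r+\dots$. By the unstable manifold theorem, it has a unique solution $U^{\rm in}_\lambda$ tending to zero at $r=0$. This solution is analytic in $(r,\lambda)$, and $U_3^{\rm in}=r$. By compactness and uniqueness, our solution converges to $U^{\rm in}_\lambda$ as $m\to0$, locally uniformly on $(0,\sqrt K/2]$ and uniformly in $\lambda$.

**Step 3. The outer sonic point.** For $(m,\lambda)=(0,3)$, the field (A.1) has a node at $r=U=\sqrt K$. Its eigenvalues are $-2\sqrt K$, along the curve $U=r$, and $-(1+3K)\sqrt K$. Their ratio lies in $(\frac12,2)\setminus\{1\}$, so there is no resonance. Poincaré's linearization theorem continues this curve to solutions $U^{\rm out}_{m,\lambda}$ on $[\sqrt K/2,2]$, analytic in $(r,m,\lambda)$.

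**Step 4. Matching.** We claim that $\partial_\lambda(U^{\rm in}_\lambda-U^{\rm out}_{0,\lambda})\ne0$ at $r=\sqrt K/2$, $\lambda=3$. Otherwise the two derivatives would join to a function $U_1$ analytic on $[0,\sqrt K]$. Set $\Delta_\pm=\frac32(1\pm K)$. Linearizing (1.4), we find that $F=r^2(1-r^2/K)U_1$ solves

$$\partial_rF+\frac{2\Delta_+r}{K-r^2}F=r^2,\qquad\text{so}\qquad F=(K-r^2)^{\Delta_+}\int_0^r\frac{\xi^2\,d\xi}{(K-\xi^2)^{\Delta_+}} .$$

Near $\sqrt K$, this is an analytic function plus

$$\frac{K^{3/2-\Delta_+}\,\Gamma(\frac32)\,\Gamma(1-\Delta_+)}{2\,\Gamma(\frac52-\Delta_+)}\,(K-r^2)^{\Delta_+}.$$

For $K\ne\frac13,\frac23$, the coefficient is nonzero and the exponent is not an integer. This is a contradiction. By the intermediate value theorem, the inner and outer solutions agree for some $\lambda(m)\to3$.

**Step 5. The estimates.** Assertions 1–3 are checked in three regions. For $r\le Lm$, they follow from smooth convergence to Michel's flow and Step 1. For $Lm\le r\le1/L$, the functions $D-1$ and $r\partial_rD$ are $O(1/L)$, so $\kappa=(1+O(1/L))\sqrt K/r$. For $r\ge1/L$, we have $D\to1-r^2/K$ and $\kappa\to\sqrt K/r$. ∎

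## Appendix B. Mode stability for small masses

A *mode* is a $C^3$ solution $w=e^{\zeta t}w_0$ of $\tilde Pw=0$, with $w_0$ stationary, on a shell containing $[r_1,r_2]$ in its interior.

**Proposition B.1.** *Let $0<K<\frac13$ and let $m$ be small. Every mode with $\operatorname{Re}\zeta\ge0$ is a multiple of $1$ or of $e^{\tilde\psi}$. For neither of these modes $w$ is there a $C^3$ solution $tw+e^{\zeta t}w_1$ with $w_1$ stationary.*

### B.1 The radial equation

Write $w=e^{\nu\tau/2}e^{-i\sigma t_a}z(x)Y_l$, where $Y_l$ is a spherical harmonic of degree $l$ and $\sigma=\omega-i\beta$. Then $\operatorname{Re}\zeta=\nu/2-\beta$. With $A=r^2W^{-2s}$, equations (2.5) and (1.4) give

$$(Az')'=A(q-\sigma^2)z,\qquad q=KD\frac{l(l+1)}{r^2}+\frac{(1-K^2)\lambda^2D}{4W^2}>0. \tag{B.1}$$

Put $\mathcal E=Dr^{-2}\mathcal S$. The function $Z=A^{1/2}z$ satisfies

$$Z''=(V-\sigma^2)Z,\qquad V\in V_*B+\mathcal E,\qquad V_*=Kl(l+1)\frac{D(r_0)}{r_0^2}. \tag{B.2}$$

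Since $\nu/2<2$, we need only consider $\beta\le2$. At $r_i$, the Frobenius exponents for $w_0$ are $0$ and $i\sigma/\kappa_i$, and $\beta/\kappa_i<3$. So $C^3$ solutions are analytic there, and are determined by their restriction to $(r_1,r_2)$. A mode therefore corresponds to a solution such that $e^{-i\sigma|x|}Z$ is analytic in $r$ at both endpoints.

If $\beta<0$, then $z$ decays. Multiplying (B.1) by $\bar z$ and integrating gives $\sigma^2>0$, which is impossible. By complex conjugation, we may thus assume $0\le\beta\le2$ and $\omega\ge0$.

### B.2 Large angular momentum

**Lemma B.2.** *There is $l_0$, independent of $m$ and $\sigma$, such that no such mode has $l\ge l_0$.*

*Proof.* We use the Darboux transformation in the following form. Suppose that $Z''=QZ$ and that $\Pi=Q-p'-p^2$ has no zeros. Put

$$Y=\Pi^{-1/2}(Z'-pZ),\qquad \hat p=p+\frac{\Pi'}{2\Pi}.$$

Then

$$Y'+\hat pY=\Pi^{1/2}Z,\qquad Y''=(Q+\hat p^2-p^2-p'-\hat p')Y. \tag{B.3}$$

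We construct nonzero functions $Z_0=Z,Z_1,Z_2,Z_3$ with $Z_j''=Q_jZ_j$, where

$$Q_j\in V_*B+(i\sigma-k_j)^2+\mathcal E,\qquad k_j\in j\kappa+\frac D{lr}\mathcal S, \tag{B.4}$$

and such that $e^{-(i\sigma-j\kappa_i)|x|}Z_j$ is smooth in $r$ at $r_i$. We shall use that $\mathcal S'\subset Dr^{-1}\mathcal S$, that $m/r\in\mathcal S$, and that $\mathcal E=m^{-2}B\mathcal S$.

Given $Z_j$, let $\gamma_j=(2k_j+\kappa)(r_0)$ and choose

$$p=(i\sigma-k_j)a+B\,\frac{\gamma_j-2k_j-\kappa}{2a}.$$

The quotient lies in $m^{-1}\mathcal S$. Using (2.6) and $a^2=1-B$, we find

$$\Pi\in B(\Xi+m^{-2}\mathcal S),\qquad \Xi=V_*-\sigma^2-i\sigma\gamma_j .$$

We claim that the constant $\Xi$ satisfies $|\Xi|\ge clm^{-2}$. Note that $V_*\asymp l^2m^{-2}$ and $\operatorname{Re}\gamma_j\asymp|\gamma_j|\asymp m^{-1}$. If $|\sigma|/\sqrt{V_*}\notin[\frac12,2]$, then $|\Xi|\ge c(V_*+|\sigma|^2)$. Otherwise $\omega\asymp l/m$, and

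$$|\operatorname{Im}\Xi|=|2\omega\beta-\omega\operatorname{Re}\gamma_j-\beta\operatorname{Im}\gamma_j|\ge clm^{-2}.$$

Hence $\Pi\in B\,\Xi\,(1+l^{-1}\mathcal S)$, which has no zeros for large $l$. Moreover,

$$\hat p=p-\kappa a+\epsilon,\qquad \epsilon\in\frac D{lr}\mathcal S .$$

By (B.3), the new potential differs from $Q_j$, modulo $\mathcal E$, by

$$-2(i\sigma-k_j)\kappa(a^2+B)+\kappa^2+2i\sigma a\epsilon .$$

This is (B.4) with $k_{j+1}=k_j+\kappa-a\epsilon$. At $r_i$, the operator $\partial_x-p$ gains a factor $D$ and $\Pi^{-1/2}$ loses $D^{1/2}$, which gives the required endpoint behavior. The function $Z_{j+1}=Y$ is nonzero by the first identity in (B.3).

Now put $\varsigma=\sigma+ik_3$. Since $\beta\le2$ and $\kappa\ge\frac9{10}$, we have

$$\operatorname{Im}\varsigma\ge\kappa/2\ge c/r$$

for large $l$, and $Z_3$ decays exponentially at both ends. Multiply its equation by $\overline{\varsigma Z_3}$, integrate, and take imaginary parts. Since $\varsigma'\in\mathcal E$,

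$$\int\frac1r\Big(|Z_3'|^2+(V_*B+|\varsigma|^2)|Z_3|^2\Big)dx\le C\int\frac D{r^2}|Z_3|\big(|Z_3'|+|\varsigma||Z_3|\big)dx .$$

Because $D/r\le Cl^{-1}\sqrt{V_*B}$, the right side is at most $C/l$ times the left side. Thus $Z_3=0$ for large $l$, a contradiction. ∎

### B.3 Bounded angular momentum

Fix $l$. For $|\beta|\le3$ and small $m$, let $z_{\rm in}$ be the solution of (B.1) such that $e^{i\sigma x}z_{\rm in}$ is analytic and nonzero at $r_1$. It is unique up to a factor, because $\kappa_1$ is large.

**Lemma B.3.** *There are $c,C>0$, independent of $m$ and $\sigma$, such that on $\{(1+|\sigma|)r\le c\}$ the function $z_{\rm in}$ has no zeros and*

$$|z_{\rm in}'/z_{\rm in}+i\sigma-\eta_0|\le C|\sigma|D,$$

*where $\eta_0$ is independent of $\sigma$ and $0\le\eta_0\le C/r$.*

*Proof.* Let $\eta_0=z_{\rm in}'/z_{\rm in}$ at $\sigma=0$. By (B.1), $\eta_0\ge0$ and $(A\eta_0)'\le Aq\le CD$. Hence $A\eta_0\le C(r-r_1)$.

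The function $y=A(z_{\rm in}'/z_{\rm in}+i\sigma-\eta_0)$ is $O(r-r_1)$ at $r_1$, and it solves

$$y'+2\eta_0y=2i\sigma y-y^2/A+i\sigma(A'+2A\eta_0).$$

Fix a small $\epsilon>0$. As long as $|y|\le\epsilon A/r$, we obtain

$$|y|'\le(6+\epsilon/r)|y|+C|\sigma|(r-r_1).$$

For small $r$ we have $(\log(r-r_1))'\asymp1/r$, and this dominates $2(6+\epsilon/r)$. Integration from $x=-\infty$ gives $|y|\le C|\sigma|r(r-r_1)\le C|\sigma|AD$. For small $c$, this improves the assumed bound. ∎

**Lemma B.4.** *For fixed $l$, the frequencies of the modes with $0\le\beta\le2$ stay bounded as $m\to0$.*

*Proof.* Suppose that $m\to0$ and $\omega\to\infty$ along a sequence of modes. Write $Z=e^{i\sigma x}\phi$, so that $\phi''+2i\sigma\phi'=V\phi$.

Near $r_2$, expand $\phi=\sum\phi_n\xi^n$ and $V=\sum_{n\ge1}V_n\xi^n$ in $\xi=e^{-2\kappa_2x}$. The series for $V$ converges on a disc independent of $m$, and

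$$4n\kappa_2(n\kappa_2-i\sigma)\phi_n=\sum_{j\ge1}V_j\phi_{n-j}. \tag{B.5}$$

Normalize $\phi_0=1$. At a fixed large $x=x_2$, this gives $\phi=1+O(1/\omega)$ and $\phi'=O(1/\omega)$.

We have $\int_x^{x_2}|V|\,dx\le C/r$. Fix $c'>0$ smaller than the constant $c$ of Lemma B.3. Variation of constants gives

$$\phi=1+O\big(1/(\omega r)\big),\qquad \phi'=O(1/r)$$

on the part of $[-1,x_2]$ where $\omega r\ge c'$. On the remaining part, Lemma B.3 gives $(\log|z|)'\ge-\beta-C|\sigma|D$, and the integral of $|\sigma|D\,dx$ over this part is bounded. Hence $|Z|\le C$ on all of $[-1,x_2]$.

Let $J=\operatorname{Im}(\bar ZZ')$, so that $J'=2\omega\beta|Z|^2$. For fixed small $\epsilon>0$, the bounds above give $J(\epsilon)\ge(1-o(1))\omega$. On $x\le-\epsilon$ we have $|V|\le Cm^{-2}e^{-c|x|/m}$. Integration from $-\infty$ then gives $Z'/Z=-i\sigma+o(1)$ at $-\epsilon$, so $J(-\epsilon)\le0$. Therefore $(1-o(1))\omega\le C\epsilon\omega$, with $C$ independent of $\epsilon$. This is a contradiction. ∎

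*Proof of Proposition B.1 and Theorem 1.2(b).* It remains to consider fixed $l$ and $\sigma$ in a bounded part of $\{|\beta|<3\}$.

Normalize $z_{\rm in}$ to equal $1$ at a small fixed radius. Define $z_{\rm out}$ by (B.5) with $\phi_0=1/\Gamma(1-i\sigma/\kappa_2)$, so that it is entire in $\sigma$. Their Wronskian $\mathcal W_m(\sigma)$ vanishes at every mode frequency. This includes the case $i\sigma/\kappa_2\in\mathbb N$, where $z_{\rm out}$ either spans the regular solutions or vanishes identically. Away from these values, zeros of $\mathcal W_m$ are mode frequencies, and a solution $tw+e^{\zeta t}w_1$ forces a multiple zero.

As $m\to0$, (B.2) converges to

$$Z''=\Big(\frac{l(l+1)}{\sinh^2x}+\frac{\Delta_+\Delta_--2}{\cosh^2x}-\sigma^2\Big)Z,\qquad r=\sqrt K\tanh x .$$

By Lemma B.3, every limit of $z_{\rm in}$ is bounded at $r=0$. It is therefore a nonzero multiple of

$$\tanh^l\!x\,\cosh^{i\sigma}\!x\;{}_2F_1\big(a_+,a_-;l+\tfrac32;\tanh^2x\big),\qquad a_\pm=\tfrac12(l+\Delta_\pm-i\sigma).$$

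By Gauss's connection formula, $\mathcal W_m$ converges locally uniformly to a nowhere vanishing multiple of $1/(\Gamma(a_+)\Gamma(a_-))$. The zeros of the limit are

$$i\sigma=l+\Delta_\pm+2n,\qquad n\ge0 .$$

We apply Hurwitz's theorem, recalling that $\nu/2\to\Delta_+$.

If $K<\frac13$, then $\Delta_-+1>\Delta_+$. The only limiting zeros with $\beta\le\Delta_+$ are the two simple zeros with $l=n=0$, and they satisfy $\beta\in(1,2)$. The two nearby zeros of $\mathcal W_m$ are simple. They are accounted for by $w=1$ and $w=e^{\tilde\psi}$, for which $\beta=(1\pm K)\lambda/2$. This proves Proposition B.1.

If $K>\frac13$, take $l=1$. The zero near $i\sigma=1+\Delta_-\in(1,2)$ gives a smooth mode with $\operatorname{Re}\zeta\to\Delta_+-\Delta_--1=3K-1$. This proves Theorem 1.2(b). ∎

## Appendix C. Decay of sound waves on nearby stationary backgrounds

We prove Proposition 2.3. Fix $m$ so small that Proposition B.1 holds and $\gamma\ge2\nu+2$. We choose a large Sobolev index $M$, and then $d_0\gg M$. The pseudodifferential estimates below involve a number of symbol derivatives that depends only on $M$, so they are uniform in $P$.

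### C.1 The sound rays

The null bicharacteristics, parametrized by $t$, define two flows on $T^*\Sigma\setminus0$, interchanged by $\xi\mapsto-\xi$. We describe one of them and call its generator $H$. For $P$ near $\tilde P$, rays can leave, but cannot enter, a fixed shell containing $[r_1,r_2]$ in its interior.

For $\tilde P$, the frequency $\omega$ and the angular momentum $L$ are conserved. In a suitable parametrization, $\dot r^2=\omega^2/K-DL^2/r^2$. By Proposition 2.1, the recurrent rays in the cosphere bundle are of two kinds:

- the generators of the sonic horizons $r=r_i$, on which $|\xi|\asymp e^{-\kappa_it}$;
- the set $\Gamma$ of circular orbits at $r_0$, on which $|\xi|$ is constant and the normal exponents are $\pm\gamma$.

The vector field $D^{-1}(\partial_x+a\partial_{t_a})$ is spacelike. It is smooth on $\Sigma$, because $a=U/(\sqrt KW)=\pm1$ at $r_1,r_2$. Let $G$ be its symbol, restricted to the characteristic set. By (2.6),

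$$\frac d{dt_a}(\xi_x-a\omega)=-\kappa\Big(1+\frac{a\xi_x}\omega\Big)(\xi_x-a\omega).$$

Thus $HG=-\mathsf cG$ for a smooth function $\mathsf c$ of degree zero, equal to $\gamma$ on $\Gamma$. This identity extends across the sonic horizons by analyticity. On the hypersurface $\Gamma_+=\{G=0\}$ we have $dx/dt_a=a$, so $\Gamma_+$ is the unstable manifold of $\Gamma$. In particular:

$$\text{a ray in }\Gamma_+\text{ that stays in }\Sigma\text{ for a time }t\text{ starts in }\{|r-r_0|\le Ce^{-\gamma t}\}. \tag{C.1}$$

The flow on $\Gamma$ is periodic, so $\Gamma$ is $k$-normally hyperbolic for every $k$. A compact $k$-normally hyperbolic invariant manifold and its local unstable manifold persist under $C^k$-small perturbations of the flow, and move little in $C^k$ [HPS, Theorem 4.1]. Flowing out for a finite time, we obtain functions $G,\mathsf c$ for the operator $P$. They are $C^{d_0-4}$-close to those above and satisfy $HG=-\mathsf cG$.

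### C.2 A finite-time inequality

Extend $P$ to a stationary strictly hyperbolic operator on $\mathbb R\times\mathbb R^3$, flat outside a compact set, and normalize the coefficient of $\partial_t^2$ to be $1$. There are two factorizations

$$P=(\partial_t-A_\pm)(\partial_t-B_\pm)+R_\pm .$$

Here $A_\pm,B_\pm$ are first order spatial operators with imaginary principal symbols, $B_+-B_-$ is elliptic, and $R_\pm$ has order zero. For a solution $w$, the half-waves $w_\pm=(\partial_t-B_\pm)w$ satisfy $(\partial_t-A_\pm)w_\pm=-R_\pm w$.

By Egorov's theorem, $e^{tA_\pm}$ transports the squared $H^M$ norm along rays, multiplying it by a factor $J_t=\exp\int_0^tF$. Here

$$F=F_0+2M\,H\log|\xi|,$$

and $F_0$ is independent of $M$.

Consider $\tilde P$. The function $e^{-\nu\tau/2}w$ solves the Klein–Gordon equation underlying (B.1), whose energy is conserved and is positive near $r_0$. Hence $F$ has mean $\nu$ on the orbits in $\Gamma$. On the sonic horizons its mean tends to $-\infty$ as $M\to\infty$. For large $M$ it follows that, along all ray segments in $\Sigma$,

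$$J_t\le Ce^{2\nu t},\qquad J_t\exp\Big(-2\int_0^t\mathsf c\Big)\le Ce^{-2t}. \tag{C.2}$$

Indeed, otherwise averages over long segments would converge to an invariant probability measure on which $F$ has mean at least $2\nu$, or $F-2\mathsf c$ has mean at least $-2$. Such a measure is carried by the recurrent rays, where both alternatives fail.

For fixed $T$, the bounds (C.1) and (C.2) remain true for $t\le T$, with $C$ doubled, when $P$ is close enough to $\tilde P$.

Choose radial cutoffs $\chi,\chi_1,\chi_2$ supported in the interior of $\Sigma$, each equal to $1$ on a shell containing the support of the previous one. We require $\chi=1$ on a shell $\Sigma^0$ containing $[r_1,r_2]$ in its interior. Let $\mathcal G_\pm=\mathrm{Op}(\chi_2G_\pm)$, where $G_\pm$ are the symbols for the two flows. For data $\mathbf w=w[0]$ supported in $\Sigma$, define

$$\|\mathbf w\|_P=\|\mathbf w\|_M+\sum_\pm\|\mathcal G_\pm w_\pm(0)\|_{H^M},\qquad \mathcal T_P\mathbf w=\chi\,w[T].$$

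**Lemma C.1.** *There is $C$ such that, for every $T\geq1$ and every $P$ in a neighborhood of $\tilde P$ depending on $T$,*

$$\|\mathcal T_P\mathbf w\|_P\le CTe^{-T}\|\mathbf w\|_P+C_T\|\mathbf w\|_{M-1}.$$

*Proof.* Let $\mathcal R$ denote any quantity that is bounded, for every $\epsilon>0$, by $\epsilon\|\mathbf w\|_P+C_{\epsilon,T}\|\mathbf w\|_{M-1}$. Fix a sign, drop it from $A$ and $\mathcal G$, and let $\phi=w_\pm(0)$. Then $\|w_\pm(t)-e^{tA}\phi\|_{H^M}=\mathcal R$.

Let $\mathsf q$ be a symbol of order zero, supported over $\{\chi_2=1\}$ and vanishing near $\Gamma_+$. Dividing it by $G$ and interpolating, we obtain

$$\|\mathrm{Op}(\mathsf q)\phi\|_{H^M}\le C_{\mathsf q}\big(\|\mathcal G\phi\|_{H^{M-1}}+\|\phi\|_{H^{M-1}}\big)=\mathcal R. \tag{C.3}$$

**Step 1. No concentration at $r_0$.** Let $\chi_\ell$ be a cutoff to $|r-r_0|\le\ell$, and put $\vartheta=\int_{r_0}^r\chi_\ell^2\,dr=O(\ell)$. The principal symbol of $i[\mathcal G,\vartheta]$ is $\chi_\ell^2\{G,r\}$. On $\Gamma$ we have $dr/dt=0$, so there $\{G,r\}$ equals the nonzero $\partial_r$-component of the vector field defining $G$. Hence $\{G,r\}$ is bounded away from zero near $\Gamma_+$, for $r$ near $r_0$.

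Pair the commutator with $\langle\nabla\rangle^M\phi$. Gårding's inequality and (C.3) give

$$\|\chi_\ell\phi\|_{H^M}\le C\ell^{1/2}\|\mathbf w\|_P+\mathcal R. \tag{C.4}$$

For $\ell$ bounded below, this estimate is trivial.

**Step 2. The $H^M$ norm.** Take $\ell=Ce^{-\gamma t}$ with $C$ large. By Egorov's theorem and (C.1), the operator $\chi_1e^{tA}(1-\chi_\ell)$ equals $e^{tA}\mathrm{Op}(\mathsf q)$ modulo order $-1$, with $\mathsf q$ as in (C.3). Apply (C.2) and (C.4) to the remaining piece $\chi_\ell\phi$. For $t\le T$ we find

$$\|\chi_1w[t]\|_M\le Ce^{(\nu-\gamma/2)t}\|\mathbf w\|_P+\mathcal R\le Ce^{-t}\|\mathbf w\|_P+\mathcal R. \tag{C.5}$$

**Step 3. The commuted norm.** Put $A^\sharp=A-\mathrm{Op}(\chi_2\mathsf c)$. Since $HG=-\mathsf cG$, the function $\mathfrak f=(\partial_t-A^\sharp)\mathcal Gw_\pm$ satisfies

$$\|\chi_1\mathfrak f\|_{H^M}\le C\|\chi_1w[t]\|_M+\mathcal R,\qquad \|\mathfrak f\|_{H^{M-2}}=\mathcal R .$$

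No ray travels from $\operatorname{supp}(1-\chi_1)$ to $\operatorname{supp}\chi$, so $\chi e^{tA^\sharp}(1-\chi_1)$ has order $-2$. By (C.2), for any function $y$,

$$\|\chi e^{tA^\sharp}y\|_{H^M}\le Ce^{-t}\|y\|_{H^M}+C_T\|y\|_{H^{M-2}} .$$

Duhamel's formula and (C.5) now give

$$\|\chi\mathcal Gw_\pm(T)\|_{H^M}\le CTe^{-T}\|\mathbf w\|_P+\mathcal R .$$

The commutators of $\chi$ with $\mathcal G$ and $B_\pm$ are controlled by (C.5). This proves the lemma. ∎

### C.3 Proof of Proposition 2.3

Let $\mathcal K_P$ be the span of $\chi\,1[0]$ and $\chi\,e^\psi[0]$. It is invariant under $\mathcal T_P$. Write $\operatorname{dist}_P$ and $\operatorname{dist}_-$ for the distances to $\mathcal K_P$ in $\|\cdot\|_P$ and in $\|\cdot\|_{M-1}$.

The two norms are uniformly equivalent on $\mathcal K_P$. Hence a nearest point for the weak norm is also a nearest point for the strong norm, up to a factor independent of $T$. Fix $T$ so large that Lemma C.1 holds with first constant at most $\frac12$ and also gives

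$$\operatorname{dist}_P(\mathcal T_P\mathbf w)\le\tfrac12\operatorname{dist}_P(\mathbf w)+C\operatorname{dist}_-(\mathbf w). \tag{C.6}$$

We also take $T$ so large that $w[T]$ on $\Sigma$ is determined by $\mathbf w|_{\Sigma^0}$. This is possible because the flow is strictly supersonic outside $\Sigma^0$.

**The unperturbed operator.** Hennion's theorem [He] says the following. Suppose that an operator is bounded in a strong and in a weak norm, that the strong unit ball is precompact in the weak norm, and that $\|\mathcal T\mathbf w\|\le\frac12\|\mathbf w\|+C\|\mathbf w\|_{\rm weak}$. Then its essential spectral radius is at most $\frac12$. This applies to $\mathcal T_{\tilde P}$.

An eigenvector with eigenvalue $z$, $|z|\ge1$, gives a solution on $\Sigma^0$ with $w(t+T)=zw(t)$. Its Fourier coefficients in $t$ are modes with $\operatorname{Re}\zeta\ge0$. By Proposition B.1, the eigenvector lies in $\mathcal K_{\tilde P}$. In the same way, a Jordan chain would give a solution $tw+e^{\zeta t}w_1$, which is excluded. Hence, for some $\theta<1$,

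$$\operatorname{dist}_{\tilde P}(\mathcal T_{\tilde P}^j\mathbf w)\le C\theta^j\|\mathbf w\|_{\tilde P}. \tag{C.7}$$

**Proof of (i).** Take any sequence $(P_k,d\psi_k)\to(\tilde P,d\tilde\psi)$ and data with $\|\mathbf w_k\|_{P_k}\le1$. A subsequence converges in $\|\cdot\|_{M-1}$ to some $\mathbf w$ with $\|\mathbf w\|_{\tilde P}\le1$. For each fixed $j$, we then have $\mathcal T_{P_k}^j\mathbf w_k\to\mathcal T_{\tilde P}^j\mathbf w$ in that norm. Iterating (C.6) and using (C.7), we obtain

$$\limsup_k\operatorname{dist}_{P_k}(\mathcal T_{P_k}^n\mathbf w_k)\le2^{-n}+C\sum_{j<n}2^{-(n-1-j)}\theta^j\le\tfrac14,$$

for a large $n$ that does not depend on the sequence.

It follows that $\mathcal T_P^n$ has norm at most $\frac12$ on the quotient by $\mathcal K_P$, for all $(P,d\psi)$ in a neighborhood of $(\tilde P,d\tilde\psi)$. Iterate this, starting from $\chi w[0]$, and use $\|\chi w[0]\|_P\le C\|w[0]\|_{M+1}$. This gives exponential decay on $\Sigma^0$ at the times $jnT$. The energy estimate over bounded time intervals extends it to all of $\Sigma$ and all $t$.

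**Proof of (ii).** Suppose that $P_k\to\tilde P$ have nonconstant solutions $w_k$ with stationary differential, and write $\partial_tw_k=c_k$. Subtract constants so that $w_k(0)$ has mean zero on $\Sigma^0$. Normalize $\mathbf w_k=\chi w_k[0]$ by $\|\mathbf w_k\|_{M-1}=1$. Then $c_k$ is bounded, and

$$\mathcal T_{P_k}\mathbf w_k=\mathbf w_k+c_kT\,\chi\,1[0].$$

Lemma C.1 bounds $\|\mathbf w_k\|_{P_k}$. So a subsequence converges in the weak norm to a nonzero generalized eigenvector of $\mathcal T_{\tilde P}$ with eigenvalue $1$. By the analysis above, this limit is a multiple of $\chi\,1[0]$. Its mean is zero, so it vanishes, a contradiction. ∎
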